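\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\Sc}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Lel}{L^{\rm el}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title[Collapse of a heated granular gas]{Finite-time collapse on the torus for the Boltzmann equation for granular media with thermal force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Boltzmann equation for inelastic hard spheres heated by a white-noise bath, on the three-dimensional torus, with a constant restitution coefficient close to $1$. Global solutions are known to exist near the equilibrium. We prove that global regularity fails for general smooth data. Any smooth state with positive density, the equilibrium included, can be modified in an arbitrarily small ball, and by an arbitrarily small amount in $L^1$, so that the solution blows up at one point in finite time. Near that point the gas is in local equilibrium with the bath and follows an explicit focusing flow. At the center, the density grows like $(T-t)^{-3}$ and the temperature vanishes like $(T-t)^2$. The singularity is stable, up to finite codimension, under perturbations without any symmetry. The proof rests on the linearized equation: we show that the heated equilibrium is stable at every wavelength, and we derive from this an energy estimate which remains valid as the Knudsen number tends to zero during the collapse.
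\end{abstract}

\maketitle

\noindent\textbf{Mathematics Subject Classification (2020)}: 35Q20, 35B44, 76P05, 76T25.

\noindent\textbf{Keywords}: inelastic Boltzmann equation; granular media; thermal bath; finite-time blow-up; hypocoercivity; hydrodynamic regime.

\tableofcontents

\section{Introduction}

\subsection{The model}
We study the equation
\begin{equation}\label{eq:B}
\partial_t f+v\cdot\nabla_x f=Q(f,f)+\lambda\Delta_v f,\qquad x\in\T^3=\R^3/\mathbb Z^3,\quad v\in\R^3 .
\end{equation}
It describes hard spheres with restitution coefficient $e=1-\lambda\in(0,1)$, shaken by a white-noise bath. With $V=v-v_*$ and $\sigma\in\mathbb S^2$, the velocities after a collision are
\[
v'=v-\tfrac{1+e}{4}(V-|V|\sigma),\qquad v'_*=v_*+\tfrac{1+e}{4}(V-|V|\sigma).
\]
The collision operator is $Q(g,h)=Q^+(g,h)-h\,\nu[g]$, where $\nu[g]=4\pi|\cdot|*g$ and
\[
\int Q^+(g,h)\,\psi\,dv=\iiint g(v_*)\,h(v)\,\psi(v')\,|V|\,d\sigma\,dv_*\,dv .
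\]
A collision conserves mass and momentum, and lowers $|v|^2+|v_*|^2$ by $\frac{1-e^2}{4}|V|(|V|-V\cdot\sigma)$.

For small $\lambda$ there is a unique homogeneous steady state $G=G_\lambda$ of mass $1$ and momentum $0$. By scaling, the steady state of density $\rho$ and mean velocity $u$ is
\begin{equation}\label{eq:family}
\rho^2\,G\big(\rho^{1/3}(v-u)\big).
\end{equation}

\subsection{Function spaces}
We write $\la w\ra=(1+|w|^2)^{1/2}$, denote the Schwartz class by $\Sc$, and set $m(w)=\exp(b\la w\ra^\beta)$ with $b>0$, $\beta\in(0,1)$. For a function of the velocity,
\[
|h|_s=\int|h|\la w\ra^s dw,\qquad \|h\|_q=\|\la w\ra^q h\|_{L^2},\qquad \|h\|_{q,+}^2=\|h\|_{q+1/2}^2+\|\nabla h\|_q^2 .
\]
The last two norms define $L^2_q$, with scalar product $\la\cdot,\cdot\ra_q$, and $H_{q,+}$, which embeds compactly in $L^2_q$. The norm dual to $\|\cdot\|_{q,+}$ for $\la\cdot,\cdot\ra_q$ is $\|\cdot\|_{q,*}$, so that $\|h\|_{q,*}\le\|h\|_{q-1/2}$. We drop the index $q$ when it is fixed.

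\subsection{Main and known results}\subsubsection{Cauchy theory}
The homogeneous equation is globally well posed \cite{GPV}. For small $\lambda$, its steady state was shown to be unique and stable by Mischler and Mouhot \cite{MM}. Tristani \cite{T} constructed global solutions of \eqref{eq:B} for data close in $W^{s,1}_xL^1_v(m)$, $s>6$, to $G$ or to a homogeneous distribution. Without the bath, global solutions are known near vacuum \cite{A} and in a nearly elastic hydrodynamic regime \cite{ALT}. For general data the lack of an entropy bound leaves the Cauchy problem open; see the reviews \cite{V,CHMR}. We show that smooth solutions of \eqref{eq:B} need not be global.

\begin{theo}\label{th:main}
There is $\lambda_0>0$ such that the following holds for $0<\lambda\le\lambda_0$. Let $f_0\in C^\infty(\T^3;\Sc)$ be nonnegative, with $\int f_0\,dv>0$ at every $x$, and let $\varepsilon>0$. There are $T\in(0,\varepsilon)$ and a nonnegative $f_{in}\in C^\infty(\T^3;\Sc)$ such that
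\begin{equation}\label{eq:close}
f_{in}=f_0\ \text{ for }|x|\ge\varepsilon,\qquad \iint|f_{in}-f_0|\,\la v\ra^2\,dx\,dv\le\varepsilon ,
\end{equation}
with the following properties.
\begin{itemize}
\item[(i)] Equation \eqref{eq:B} has a nonnegative classical solution on $[0,T)$ with datum $f_{in}$. It is the only solution for which $\sup_x|f(t,x,\cdot)|_3$ is locally bounded in time. For every $r>0$, $\|f(t,x,\cdot)\|_{20}$ is bounded on $[0,T)\times\{|x|\ge r\}$.
\item[(ii)] Put $\tau=T-t$, and define $\xi$ and $\bar\rho$ by
\[
x=(\tau+|\xi|^4)\,\xi,\qquad \bar\rho=(\tau+|\xi|^4)^{-2}(\tau+5|\xi|^4)^{-1}.
\]
For $t<T$ and $x$ in a fixed neighborhood of $0$,
\begin{equation}\label{eq:profile}
\big\|\bar\rho^{-2}f\big(t,x,-\xi+\bar\rho^{-1/3}\,\cdot\,\big)-G\big\|_{20}\le C\,(\tau+|\xi|^4)^{1/2}.
\end{equation}
In particular $\int f(t,0,v)\,dv=(T-t)^{-3}\big(1+O(\sqrt{T-t})\big)$.
\item[(iii)] There are integers $n,q$, a finite-dimensional space $\mathcal V\subset C_c^\infty(\T^3\times\R^3)$ and a nonnegative $f_*\in f_{in}+\mathcal V$ with the following property. Every nonnegative datum in $C^\infty(\T^3;\Sc)$ which is close enough to $f_*$ in $H^n_{x,v}(\la v\ra^q)$ can be corrected by an element of $\mathcal V$ so that {\rm (i)} and {\rm (ii)} hold.
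\end{itemize}
If $f_0=G$, then $f_{in}\in W^{s,1}_xL^1_v(m)$ for every $s$, and $\la v\ra^2$ can be replaced by $m$ in \eqref{eq:close}.
\end{theo}

Thus the equation of \cite{T}, on the same torus and in the same range of small inelasticity, has smooth data arbitrarily close to $G$ in $L^1_{x,v}(m)$ which have no global solution in the spaces of that paper. By \eqref{eq:profile}, the temperature at the center is of order $(T-t)^2$. The density profile at the final time is $\bar\rho=\frac15|x|^{-12/5}$. The theorem does not cover velocity-dependent restitution coefficients, and it says nothing about weak continuations after $T$.

We are not aware of an earlier proof of blow-up for \eqref{eq:B} on the torus. For \emph{unheated} granular hydrodynamics, density blow-up is described in \cite{ELM,FMAL,KLM}, and loss of smoothness is proved in \cite{Roz}. The idea that the collapse is a flow by inertia appears in \cite{ELM}. A one-dimensional kinetic model is studied in \cite{CSWX}. The works closest in method are those of Bedrossian et al.\ \cite{BCG} and Jiang et al.\ \cite{JSWZZ}. They lift Euler implosions to the elastic Landau and Boltzmann equations for kernels $|V|^\gamma$ with $\sqrt3<\gamma\le2$, a range which excludes hard spheres.

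\subsubsection{The linearized equation}
For a function $g$ we put $L_gh=Q(g,h)+Q(h,g)+\lambda\Delta h$. We write $L=L_G$ and, for a wave vector $k\in\R^3$, $L(k)=L-ik\cdot w$. The spectral gap of \cite{T} concerns a fixed torus. The collapsing region eventually contains arbitrarily many mean free paths, so we need all wavelengths for one fixed $\lambda$. Here is a rough form of Propositions \ref{pr:spec} and \ref{pr:symb}.

\begin{theo}
For $0<\lambda\le\lambda_0$ and $q$ large, there are $C,c>0$ such that
\[
\|e^{tL(k)}h\|_q\le Ce^{-ct\min(1,|k|^2)}\|h\|_q\qquad\text{for all }k\in\R^3,\ t\ge0 .
\]
\end{theo}

The dispersion relations of $L(k)$ for small $k$ were studied by Rey \cite{Rey}, following \cite{EP}. We do not use these results.

\subsection{Method of proof}
We write $f$ as a perturbation of \eqref{eq:family}, where $(\rho,u)$ is a pressureless flow which focuses at the origin. The local time scale of this flow is $\ell=\tau+|\xi|^4$, while the collision frequency is of order $\ell^{-2}$. A direct estimate of the linearized equation therefore loses a factor $\exp(C/\tau)$.

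The main step reduces the growth rate from $\ell^{-2}$ to $\ell^{-1}$. We build a dissipative norm for $L(k)$ which depends regularly on $k$. It combines the compensating functions of \cite{SK} with the semigroup norms of \cite{GMM,T}. We then apply it on balls of radius $\ell$ in the Lagrangian variable $\xi$. These balls are large enough for the transport between them to cost only $\ell^{-1}$. They are also small enough for the variation of the coefficients to be absorbed by the viscosity.

The rest follows a scheme known for fluid singularities \cite{MRRS,CGM}. Since the core shrinks, derivatives of order $n$ are damped at a rate proportional to $n/\ell$, which wins for large $n$. What remains is a finite number of Taylor coefficients of the density and momentum at the origin. They are controlled by Brouwer's theorem.

\subsection{Physical and mathematical motivations}
The bath stabilizes the homogeneous state, and one might expect it to prevent collapse. But by \eqref{eq:family} the equilibrium pressure is proportional to $\rho^{1/3}$. In our flow the pressure grows like $\tau^{-1}$ and the dynamic pressure like $\tau^{-5/2}$, so the gas cannot resist the inflow. At the same time the mean free path, of order $\tau^3$, becomes negligible compared with the core radius $\tau^{5/4}$. Hence kinetic effects do not stop the collapse either.

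\subsection{Outline of the paper}
Section \ref{sec:lin} treats the linearized operator, first with constant coefficients and then along the collapsing flow. Section \ref{sec:nl} contains the nonlinear estimates and the proof of Theorem \ref{th:main}.

\section{Properties of the linearized operator}\label{sec:lin}

\subsection{Preliminaries on the steady states}
We use the following facts from \cite{GPV,MM}, recalled in \cite[Section 2.2]{T}. For small $\lambda$, the equation $Q(G,G)+\lambda\Delta G=0$ has a unique nonnegative solution of mass $1$ and momentum $0$. For all $j,q$ it is bounded in $W^{j,1}(\la w\ra^q m)$ uniformly in $\lambda$. It converges in these spaces, as $\lambda\to0$, to a centered Maxwellian $M$. By uniqueness $G$ is radial, and by the strong maximum principle it is positive.

Let $\Lel=\KK_M-\nu[M]$ be the elastic linearized operator at $M$. On $L^2(M^{-1}dw)$ the operator $\KK_M$ is bounded, and $\Lel$ is self-adjoint and nonpositive. Its kernel is spanned by $M,w_iM,|w|^2M$, and it is invertible on the orthogonal complement \cite[Chapter 7]{CIP}.

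Put $\Theta=\frac13\int G|w|^2$ and
\[
\phi_0=2G+\tfrac13w\cdot\nabla G,\qquad \phi_i=-\partial_iG\quad(i=1,2,3),\qquad \phi_4=-\tfrac12\dv(wG).
\]
Differentiating the family \eqref{eq:family} and the dilations of $G$ gives
\begin{equation}\label{eq:ker}
L\phi_0=\dots=L\phi_3=0,\qquad L\phi_4=-\tfrac32\lambda\Delta G .
\end{equation}
Every $h$ can be written uniquely as $h=\rho\phi_0+\sum_{i=1}^3 u_i\phi_i+\theta\phi_4+\Pi h$, where $\Pi h$ has zero mass, momentum and energy. We have $\int h=\rho$, $\int hw=u$ and $\int h|w|^2=\Theta(\rho+3\theta)$. Since the energy lost in a collision is $O(\lambda|V|^2)$,
\begin{equation}\label{eq:en}
\int Lh\,|w|^2\,dw=-9\lambda\theta+O(\lambda\|\Pi h\|_5).
\end{equation}
We also set $Ph=\rho\phi_0+\sum_{i=1}^3u_i\phi_i$ and $h^\perp=h-Ph$. Then $LP=PL=0$.

\subsection{The linearized operator and its splitting}
The next lemma is an $L^2$ form of the Povzner inequality, in the spirit of \cite{BGP,ACG}.

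\begin{lem}\label{lem:Q}
For $q\ge2$, uniformly in $e\in(0,1]$,
\begin{multline*}
\big\|\,|Q^+(g,h)|+|Q^+(h,g)|\,\big\|_q\le\frac{20\pi}{q}\big(|g|_0\|h\|_{q+1}+|h|_0\|g\|_{q+1}\big)\\
+C_q\big(|g|_1\|h\|_q+|h|_1\|g\|_q\big).
\end{multline*}
\end{lem}

\begin{proof}
Let $\kappa=(1+e)/2$ and $y=(1-\sigma\cdot V/|V|)/2$. Under $d\sigma/4\pi$, $y$ is uniform on $[0,1]$. We have $|v'-v_*|=r_1|V|$ and $|v_*'-v_*|=r_2|V|$, where
\[
1-y\le r_1^2=1-\kappa(2-\kappa)y\le1-\tfrac34y,\qquad \tfrac14y\le r_2^2=\kappa^2y\le y .
\]
For fixed $y$, each of these two vectors makes a fixed angle with $V$ and has uniform azimuth. Hence
\begin{equation}\label{eq:rep}
\int_{\mathbb S^2}\big[\psi(v')+\psi(v_*')\big]d\sigma=4\pi\sum_{i=1,2}\int_0^1\big(A_{i,y}\psi(v_*+\cdot)\big)(r_iV)\,dy .
\end{equation}
Here $A_{i,y}$ averages over circles of a fixed angular radius on the spheres centered at $0$. It is a contraction of $L^2$.

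Test $|Q^+(g,h)|+|Q^+(h,g)|$ against $\la\cdot\ra^q\psi$ with $\psi\ge0$, $\|\psi\|_{L^2}=1$. By symmetry it suffices to treat the region $|v_*|\le|v|$. There $\la v'\ra\le r_1\la v\ra+3\la v_*\ra$, so
\[
|V|\la v'\ra^q\le r_1^q\la v\ra^{q+1}+C_q\la v\ra^q\la v_*\ra ,
\]
and likewise for $v_*'$ with $r_2$. Apply the Cauchy--Schwarz inequality in $v$ for fixed $v_*$ and $y$. By \eqref{eq:rep} this costs a factor $r_i^{-3/2}$. We conclude because $\int_0^1r_i^{-3/2}dy\le12$ and $\sum_i\int_0^1r_i^{q-3/2}dy\le\frac{14}{3(q+1/2)}\le\frac5q$.
\end{proof}

In particular
\begin{equation}\label{eq:bil}
\|Q(g,h)\|_{q-1/2}\le C\big(|g|_1\|h\|_{q+1/2}+|h|_1\|g\|_{q+1/2}\big).
\end{equation}
For $0\le g\in\Sc$ we split
\[
L_g=\lambda\Delta-\nu[g]+\KK_g,\qquad \KK_gh=Q^+(g,h)+Q^+(h,g)-g\,\nu[h].
\]
For $q\ge3$ the lemma gives
\begin{equation}\label{eq:K}
\|\KK_gh\|_q\le\tfrac{20\pi}{q}|g|_0\|h\|_{q+1}+C\|h\|_q .
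\end{equation}
There is $\nu_0\in(0,4\pi]$ such that $\nu[G]\ge\nu_0\la w\ra$ for all small $\lambda$. We fix an integer $q_0$ with $20\pi/(q_0-1)\le\nu_0/4$; then $q_0\ge21$. Since $\nu[g]\ge4\pi(|g|_0\la w\ra-2|g|_1)$, we obtain for $q\ge q_0$
\begin{equation}\label{eq:Gar}
2\re\la L_gh,h\ra_q\le-c\|h\|_{q,+}^2+C\|h\|_0^2,\qquad \|L_gh\|_{q,*}\le C\|h\|_{q,+}.
\end{equation}
The constants depend on $\lambda$, $q$, a lower bound for $|g|_0$ and Schwartz seminorms of $g$. Thus $L(k)$ is associated with a sectorial form on $H_{q,+}$. It has compact resolvent and generates an analytic semigroup on $L^2_q$. This semigroup decays exponentially if there is no eigenvalue with $\re z\ge0$.

\subsection{Spectral analysis of the linearized operator}
In this subsection norms are taken with $q=q_0$.

\begin{lem}\label{lem:el}
Consider sequences $\lambda\to0$, $z$ with $\re z\ge0$, $k\in\R^3$ and $h\in H_{q_0,+}$. Put $S=(z-L(k))h$.
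\begin{itemize}
\item[(a)] If $\|h\|=1$ and $\|S\|\to0$, then $(z,k)\to0$, and every weak limit point of $h$ is a nonzero element of $\ker\Lel$.
\item[(b)] If $(z,k)\to0$ and $h=\Pi h$, then eventually $\|h\|\le C\|\Pi S\|$. If moreover $\Pi S$ converges in $L^2_{q_0}$ to $S_0\in L^2(M^{-1})$, then $h\rightharpoonup-(\Lel)^{-1}S_0$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1. Gaussian decay.} Suppose that $h_0\in L^2_{q_0}$, $\re z_0\ge0$ and $(z_0+ik_0\cdot w-\Lel)h_0=S_0\in L^2(M^{-1})$. Then
\[
h_0=(z_0+ik_0\cdot w+\nu[M])^{-1}\big(\KK_M\mathbf 1_{|w|>R}h_0+\KK_M\mathbf 1_{|w|\le R}h_0+S_0\big).
\]
For large $R$, the first term defines a strict contraction of $L^2_{q_0}$, by \eqref{eq:K}. It is also a strict contraction of $L^2(\la w\ra^2M^{-1})$, since $\KK_M$ is bounded on $L^2(M^{-1})$. The other two terms belong to the latter space, and therefore so does $h_0$.

\emph{Step 2. Proof of (a).} Pair the equation with $h$ and use \eqref{eq:K} on $\mathbf 1_{|w|>R}h$. For a large fixed $R$,
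\[
\tfrac12\nu_0\|h\|_{q_0+1/2}^2\le\|\KK_G\mathbf 1_{|w|\le R}h\|+o(1).
\]
Apply \eqref{eq:rep} with $v_*$ as the variable of $h$. It shows that $\KK_G\mathbf 1_{|w|\le R}$ is an integral operator whose kernel, for each $|v_*|\le R$, lies in a bounded set of $L^2_{q_0}$. This kernel converges in $L^2_{q_0}$ as $\lambda\to0$, because dilations and circular means are strongly continuous in their parameters. So the operator converges in Hilbert--Schmidt norm, and any weak limit $h_0$ of $h$ is nonzero.

If $|z|+|k|\to\infty$ along a subsequence, divide the equation by $|z|+|k|$. In the limit $(z_1+ik_1\cdot w)h_0=0$ with $(z_1,k_1)\ne0$, which is impossible. So we may assume $(z,k)\to(z_0,k_0)$, and then $(z_0+ik_0\cdot w)h_0=\Lel h_0$. By Step 1 we can pair this with $h_0$ in $L^2(M^{-1})$. We get $h_0\in\ker\Lel$, and then $z_0=0$ and $k_0=0$.

\emph{Step 3. Proof of (b).} By \eqref{eq:en}, $\|S-\Pi S\|\le C(|k|+\lambda)\|h\|$. If the bound failed, (a) would give a nonzero element of $\ker\Lel$ with zero mass, momentum and energy, which does not exist. The limit is identified by Step 1.
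\end{proof}

\begin{prop}\label{pr:spec}
There is $\lambda_0>0$ such that for $0<\lambda\le\lambda_0$ and all $q\ge q_0$:
\begin{itemize}
\item[(i)] for $k\ne0$, $L(k)$ has no eigenvalue with $\re z\ge0$ in $L^2_q$, and the same holds for the restriction of $L$ to $\{Ph=0\}$;
\item[(ii)] the viscosity matrix
\[
\mathsf V_{ij}(k)=-\int(k\cdot w)\,w_i\,L^{-1}\big[(k\cdot w\,\phi_j)^\perp\big]\,dw,\qquad 1\le i,j\le3,
\]
is symmetric and satisfies $\mathsf V(k)\ge c|k|^2$.
\end{itemize}
\end{prop}

\begin{proof}
It suffices to take $q=q_0$. If (i) fails, there are eigenpairs $(z,h)$ along a sequence $\lambda\to0$. After a rotation the wave vector is $ke_1$ with $k\ge0$, and $(z,k)\to0$ by Lemma \ref{lem:el}(a).

\emph{Step 1. Reduction to five moments.} Write $h=h^\parallel+\Pi h$, with coordinates $Y=(\rho,u,\theta)$, and set $r=k|Y|+\lambda|\theta|$. We have
\[
\Pi(z-L(k))\Pi h=-ik\,\Pi(w_1h^\parallel)+\theta\,\Pi L\phi_4 .
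\]
Here $\Pi L\phi_4=o(\lambda)$, by \eqref{eq:ker} and because $\Delta M\in\ker\Lel$. Lemma \ref{lem:el}(b) gives $\|\Pi h\|\le Cr$.

If $k=0$, then $\rho=0$ and $u=0$. By \eqref{eq:en}, $(z+\Lambda)\theta=O(\lambda^2|\theta|)$ with $\Lambda=3\lambda/\Theta$. Hence $\theta=0$ and $h=0$, a contradiction. So $k>0$, and $Y\ne0$.

At $\lambda=0$,
\[
\Pi(w_1h^\parallel)=\frac M\Theta\Big[\sum_ju_j\big(w_1w_j-\tfrac13\delta_{1j}|w|^2\big)+\tfrac12\big(\theta-\tfrac23\rho\big)w_1(|w|^2-5\Theta)\Big].
\]
Apply Lemma \ref{lem:el}(b) to $\Pi h/r$, and use parity and the negativity of $\Lel$. We find constants $\mu_1,\dots,\mu_4>0$, the elastic transport coefficients, such that
\[
i\!\int w_1w_j\,\Pi h=k\mu_ju_j+o(r),\qquad \frac i{3\Theta}\!\int w_1|w|^2\,\Pi h=k\mu_4\big(\theta-\tfrac23\rho\big)+o(r).
\]
The mass, momentum and energy moments of the eigenvalue equation become
\begin{align}
z\rho+iku_1&=0,\label{eq:m1}\\
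(z+k^2\mu_j)u_j+ik\Theta\big(\tfrac13\rho+\theta\big)\delta_{1j}&=o(kr),\label{eq:m2}\\
(z+\Lambda)\theta+\tfrac43iku_1+k^2\mu_4\big(\theta-\tfrac23\rho\big)&=o(kr)+O(\lambda r).\label{eq:m3}
\end{align}

\emph{Step 2. The reduced system.} We may assume that $h$ is even or odd in each of $w_2$ and $w_3$. If it is odd in one of them, $Y$ reduces to a single transverse component $u_j$, and \eqref{eq:m2} forces $Y=0$. So $u_2=u_3=0$. Put
\[
\Lambda'=\Lambda+k^2\mu_4,\qquad d=\frac{2k^2\mu_4}{3\Lambda'}\in[0,\tfrac23],\qquad s=\theta-d\rho .
\]
Since $\lambda d\le Ck^2$, we have $r\le C(k|Y|+\lambda|s|)$. By \eqref{eq:m1}, the left side of \eqref{eq:m3} equals $(z+\Lambda')s+(\frac43-d)iku_1$.

Multiply \eqref{eq:m1}, \eqref{eq:m2} and \eqref{eq:m3} by $\Theta(\frac13+d)\bar\rho$, $\bar u_1$ and $\Theta\bar s/(\frac43-d)$ respectively, add, and take real parts. The terms in $ik$ cancel. Using $\lambda k|Y||s|\le\sqrt\lambda\,(k^2|Y|^2+\lambda|s|^2)$ and $\Lambda'\ge c(\lambda+k^2)$, we get
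\[
k^2|u_1|^2+\Lambda'|s|^2=o(k^2|Y|^2).
\]
Thus $|u_1|+|s|=o(|Y|)$ and $|\rho|\ge c|Y|$. Now \eqref{eq:m1} gives $z=o(k)$. Dividing \eqref{eq:m2} by $k$ then gives $(\frac13+d)\rho=o(|Y|)$, a contradiction. This proves (i).

\emph{Step 3. The viscosity.} By isotropy it suffices to consider $\mathsf V(e_1)$, which is diagonal. Let $h=L^{-1}[(w_1\phi_j)^\perp]=\theta\phi_4+\Pi h$. Lemma \ref{lem:el}(b) gives $\|\Pi h\|\le C(1+\lambda|\theta|)$. For $j=2,3$, parity gives $\theta=0$, and $\mathsf V_{jj}(e_1)\to\mu_j>0$. For $j=1$, the energy of $(w_1\phi_1)^\perp$ is $4\Theta$. So \eqref{eq:en} gives $\theta=-4\Theta/(9\lambda)+O(1)$, and
\[
\mathsf V_{11}(e_1)=-\Theta\theta+O(1)=\frac{4\Theta^2}{9\lambda}+O(1)>0 .\qedhere
\]
\end{proof}

From now on $\lambda\in(0,\lambda_0]$ is fixed, and all constants may depend on it.

\subsection{A dissipative norm at each frequency}
Fix $q\ge q_0+3$. A Hermitian form $\HH$ on $\Sc$ is called \emph{regular} if
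\[
[\HH]:=\sup\big\{|\HH(h,h')|+|\HH(Lh,h')|:\ \|h\|_{q-2}\le1,\ \|h'\|_{q-2}\le1\big\}<\infty .
\]
By \eqref{eq:Gar} and the Lax--Milgram lemma, $L-C$ is an isomorphism from $H_{q,+}$ onto its dual for large $C$. Hence
\begin{equation}\label{eq:reg}
|\HH(S,h)|\le C[\HH]\,\|S\|_*\|h\|.
\end{equation}
We put $d_k(h)=\|h^\perp\|_++\min(1,|k|)\|h\|$.

\begin{prop}\label{pr:symb}
There is a $C^1$ family of regular forms $\HH_k$, $k\in\R^3$, with $[\HH_k]+[\nabla_k\HH_k]\le C/(1+|k|)$, such that $\EE_k=\la\cdot,\cdot\ra_q+\HH_k$ satisfies
\begin{gather}
c\|h\|^2\le\EE_k(h,h)\le C\|h\|^2,\qquad 2\re\EE_k(L(k)h,h)\le-c\,d_k(h)^2,\label{eq:diss}\\
|\EE_k(S,h)|\le C\|S\|_*\|h\|_+,\qquad |\EE_k(S,h)|\le C\|S\|_*\,d_k(h)\quad\text{if }PS=0 .\label{eq:src}
\end{gather}
\end{prop}

\begin{proof}
The conditions \eqref{eq:diss} are convex in $\EE_k$. It is therefore enough to construct the forms locally in $k$ and to glue them with a finite partition of unity. A dot denotes the derivative along $\dot h=L(k)h$.

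We use twice the following consequence of compactness. If $B$ is bounded and injective on $L^2_{q-3}$, or on a closed subspace, then for each $\delta>0$
\begin{equation}\label{eq:Ehr}
\|h\|_0^2\le\delta\|h\|_+^2+C_\delta\|Bh\|_{q-3}^2 .
\end{equation}

\emph{Step 1. Near $k_0\ne0$.} Take
\[
\HH(h,h)=K_1\int_0^\infty\|e^{tL(k_0)}L(k_0)^{-1}h\|_{q-3}^2\,dt .
\]
This form is regular by Proposition \ref{pr:spec}(i). At $k=k_0$ its derivative is $-K_1\|L(k_0)^{-1}h\|_{q-3}^2$. For large $K_1$, \eqref{eq:Gar} and \eqref{eq:Ehr} give $2\re\EE(L(k_0)h,h)\le-c\|h\|_+^2$. This persists for $k$ near $k_0$, because $ik\cdot w$ is skew-symmetric in $L^2_q$ and bounded from $L^2_q$ to $L^2_{q-2}$.

\emph{Step 2. Near $k=0$.} Let $U=(\rho,u)$ and
\[
\tilde u=u+i\int(k\cdot w)\,w\,L^{-1}h^\perp\,dw .
\]
We have $\dot u=-i\frac\Theta3k\rho-i\int(k\cdot w)w\,h^\perp$ and $\dot h^\perp=Lh^\perp-i(k\cdot w\,h)^\perp$. By parity, $\phi_0$ does not contribute to $\int(k\cdot w)wL^{-1}[(k\cdot w\,h)^\perp]$. Hence
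\[
\dot\rho=-ik\cdot\tilde u+O(|k|^2\|h^\perp\|),\qquad \dot{\tilde u}=-i\tfrac\Theta3k\rho-\mathsf V(k)\tilde u+O(|k|^2\|h^\perp\|).
\]
For small fixed $\delta$ and small $k$, Proposition \ref{pr:spec}(ii) shows that
\[
\mathcal M=\tfrac\Theta3|\rho|^2+|\tilde u|^2+\delta\re\big(i\rho\,k\cdot\bar{\tilde u}\big)
\quad\text{satisfies}\quad \dot{\mathcal M}\le-c|k|^2|U|^2+C|k|^2\|h^\perp\|^2 .
\]
As in Step 1, for large $K_1$ and small $k$,
\[
\mathcal N=\|h^\perp\|^2+K_1\!\int_0^\infty\!\|e^{tL}L^{-1}h^\perp\|_{q-3}^2dt
\quad\text{satisfies}\quad \dot{\mathcal N}\le-c\|h^\perp\|_+^2+C|k|^2|U|^2 .
\]
We take $\EE_k=\mathcal N+K_2\mathcal M$, with $K_2$ large and then $|k|$ small. This form is polynomial in $k$. It differs from $\|h\|^2$ by a regular form, because $\phi_0,\dots,\phi_3\in\Sc$.

\emph{Step 3. Large $k$.} By compactness there is a finite sum $\mathcal F(h)=\sum_i|\int h\psi_i|^2$, with $\psi_i\in C_c^\infty$, such that $2\re\la Lh,h\ra_q\le-c\|h\|_+^2+\mathcal F(h)$. With $\hat k=k/|k|$, set
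\[
\HH_k(h,h)=\frac1{|k|}\int_0^R\Big(1-\frac sR\Big)\mathcal F\big(e^{-is\hat k\cdot w}h\big)\,ds .
\]
The term $-ik\cdot w$ contributes $-\mathcal F(h)+\frac1R\int_0^R\mathcal F(e^{-is\hat k\cdot w}h)\,ds$ to its derivative. The last integral is at most $C\|h\|_0^2$, independently of $R$, by the one-dimensional Plancherel theorem. The term $L$ contributes at most $C_R\|h\|^2/|k|$. So \eqref{eq:diss} holds if $R$ and then $|k|$ are large. The form is homogeneous of degree $-1$ in $k$, which gives the stated bounds.

\emph{Step 4. Sources.} The first bound in \eqref{eq:src} follows from \eqref{eq:reg}. We glue so that only the form of Step 2 is used near $k=0$. If $PS=0$, then $\EE_0(S,Ph)=0$. Therefore
\[
|\EE_k(S,Ph)|=|(\HH_k-\HH_0)(S,Ph)|\le C\min(1,|k|)\|S\|_*\|h\|,
\]
which gives the second bound.
\end{proof}

\subsection{The collapsing frame}
Fix smooth radial functions $\chi$ and $\Phi$ with values in $[0,1]$, with $\Phi$ nondecreasing in $|\xi|$, such that
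\[
\chi=1,\ \ \Phi=|\xi|^4\quad\text{for }|\xi|\le\tfrac12,\qquad \chi=0,\ \ \Phi=1\quad\text{for }|\xi|\ge1 .
\]
Let $0<T\ll\ell_0\ll1$, $\xi_0=\ell_0^{1/4}$ and $\tau=T-t\in(0,T]$. On the torus $\R^3/\ell_0^{-1}\mathbb Z^3$ define
\[
\ell=\ell_0\Phi(\xi/\xi_0)+\tau\chi(\xi/\xi_0),\qquad X(t,\xi)=\ell\,\xi,\qquad J=\nabla_\xi X .
\]
Then $\ell=\tau+|\xi|^4$ for $|\xi|\le\xi_0/2$, and $\ell=\ell_0$ for $|\xi|\ge\xi_0$. The matrix $J$ is symmetric, with $\ell/2\le J\le C\ell$, and $X(t,\cdot)$ is a diffeomorphism onto $\T^3$. The velocity $\partial_tX=-\chi(\xi/\xi_0)\xi$ does not depend on time, so $X$ is a pressureless flow. Put
\[
a=(\det J)^{1/3},\quad \omega=a^{-2},\quad \mathsf M=aJ^{-1},\quad A=-\partial_tJ\,J^{-1},\quad \mathsf b=J^{-1}\nabla a .
\]
We say that a quantity is of order $\ell^s$ if its derivatives $\partial_t^i\nabla_\xi^j$ are bounded by $C_{ij}\ell^{s-i-j/4}$, uniformly in $\ell_0$ and $T$. Then $\ell$, $a$, $J$ are of order $\ell$. The quantities $\omega$, $\mathsf M$, $A$, $\mathsf b$ are of orders $\ell^{-2}$, $1$, $\ell^{-1}$, $\ell^{-1/4}$ respectively. Moreover $a\asymp\ell$.

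Define $g$ by
\begin{equation}\label{eq:change}
f\big(t,X(t,\xi),\partial_tX(\xi)+aw\big)=a^{-6}g(t,\xi,w).
\end{equation}
We have $\partial_ta=-\frac13a\tr A$, and $Q$ is homogeneous of degree $4$ under dilations of the velocity. The chain rule turns \eqref{eq:B} into
\begin{equation}\label{eq:g}
\partial_tg+\TT g=\omega\big(Q(g,g)+\lambda\Delta_wg\big),
\end{equation}
where $\TT g=\mathsf Mw\cdot\nabla_\xi g+\mathcal Zg$ and
\[
\mathcal Zg=Aw\cdot\nabla_wg+\big(\tfrac13\tr A-\mathsf b\cdot w\big)\big(6g+w\cdot\nabla_wg\big).
\]
For $|\xi|\ge\xi_0$ we simply have $\TT=w\cdot\nabla_\xi$ and $\omega=\ell_0^{-2}$. Given $f_0$ as in Theorem \ref{th:main}, the reference state is
\[
G_*(\xi,w)=\chi\Big(\frac{\xi}{6\xi_0}\Big)G(w)+\Big(1-\chi\Big(\frac{\xi}{6\xi_0}\Big)\Big)\ell_0^6f_0(\ell_0\xi,\ell_0w).
\]
It equals $G$ for $|\xi|\le3\xi_0$. Let $\varkappa(\xi)=1$ in that ball. Outside it, let $\varkappa$ be a positive constant so small that \eqref{eq:Gar} holds for $g=G_*(\xi,\cdot)$ with $c$ replaced by $c\varkappa$, where $c$ is the constant for $G$.

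\subsection{A dissipative norm for the full linearized operator}
Consider the equation
\begin{equation}\label{eq:lin}
\partial_th+\TT h=\omega L_{G_*}h+S+S',\qquad PS'=0 .
\end{equation}
We take $h\in C_tL^2_\xi L^2_q\cap L^2_tL^2_\xi H_{q,+}$, and sources whose norm $\|\cdot\|_*$ is square integrable in $(t,\xi)$. The energy identities below are justified by mollifying in $\xi$ and truncating in $w$.

\begin{prop}\label{pr:lin}
Let $q\ge q_0+3$. There are $c_0,C_0>0$, depending on $q$ but not on $p,\ell_0,f_0,T$, such that the following holds for $p\ge-2$ and $\ell_0\le\ell_0(p,q)$. There is a quadratic functional $\E=\E(t;h)$, lying between $c_0$ and $C_0$ times $\int\ell^p\|h\|^2d\xi$, such that
\begin{multline*}
\frac{d\E}{dt}+\int\ell^p\Big(\frac{c_0\varkappa}{\ell^2}\|h^\perp\|_+^2+\frac{c_0p-C_0}{\ell}\|h\|^2\Big)d\xi\\
\le C_1\E+C_0\int\frac{\ell^p}{\varkappa}\big(\ell\|S\|_*^2+\ell^2\|S'\|_*^2\big)d\xi .
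\end{multline*}
The constant $C_1$ may depend on $p,\ell_0,f_0$, but not on $T$.
\end{prop}

\begin{proof}
\emph{Step 1. Localization.} For $|y|\le\frac52\xi_0$, an index $y$ denotes the value at $\xi=y$. Let
\[
\chi_y=\ell_y^{-3/2}\chi\big((\xi-y)/\ell_y\big),\qquad \tilde\chi_y=\ell_y^{-3/2}\mathbf 1_{|\xi-y|\le\ell_y},\qquad H=\chi_yh .
\]
On the support of $\tilde\chi_y$ we have $G_*=G$ and
\begin{equation}\label{eq:freeze}
|\ell/\ell_y-1|+|\omega/\omega_y-1|+|\mathsf M-\mathsf M_y|\le C\ell_y^{3/4}.
\end{equation}
Let $\hat H(\zeta)$ be the unitary Fourier transform of $H$ in $\xi$, and let $k=\mathsf M_y\zeta/\omega_y$. Define
\[
\E_y=\int\EE_k(\hat H,\hat H)\,d\zeta,\qquad \mathcal D_y=\omega_y\int d_k(\hat H)^2\,d\zeta .
\]
The function $H$ satisfies
\begin{multline*}
\partial_tH+\mathsf M_yw\cdot\nabla_\xi H-\omega_yLH=-\dv_\xi\big((\mathsf M-\mathsf M_y)wH\big)+(\omega-\omega_y)LH^\perp\\
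+\big[(\dv\mathsf M\cdot w)H-\mathcal ZH+(\partial_t\chi_y+\mathsf Mw\cdot\nabla\chi_y)h\big]+\chi_yS+\chi_yS' .
\end{multline*}
By \eqref{eq:diss}, the left side contributes $-c\mathcal D_y$ to $d\E_y/dt$. We bound the other contributions using
\[
\mathcal I_y=\ell_y^{-1}\int\tilde\chi_y^2\|h\|_+^2\,d\xi .
\]

Since $|\partial_tk|\le C|k|/\ell_y$, the time dependence of $\EE_k$ costs $C\mathcal I_y$.

The bracket also costs $C\mathcal I_y$. Indeed, against $\la\cdot,\cdot\ra_q$ we integrate $\mathcal Z$ by parts in $w$, which leaves at most one power of $\la w\ra$. Against $\HH_k$ we use $\|\mathcal ZH\|_{q-2}\le C\ell_y^{-1}\|H\|_+$. We also use $|\partial_t\chi_y|+|\nabla\chi_y|\le C\tilde\chi_y/\ell_y$.

The divergence term costs $C\mathcal I_y$ against $\la\cdot,\cdot\ra_q$, after an integration by parts in $\xi$. Against $\HH_k$ we use $|\zeta|[\HH_k]\le C\omega_y\min(1,|k|)$ and \eqref{eq:freeze}. This gives
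\[
C\omega_y^{1/2}\ell_y^{3/4}\Big(\int\|H\|^2d\xi\Big)^{1/2}\mathcal D_y^{1/2}\le C\,\mathcal I_y^{1/2}\mathcal D_y^{1/2}.
\]

The term $(\omega-\omega_y)LH^\perp$ has no mass and no momentum. By \eqref{eq:src} and \eqref{eq:freeze} it costs $C\ell_y^{3/4}\mathcal D_y$. The two sources are estimated by \eqref{eq:src} and Young's inequality. Altogether, for small $\ell_0$,
\begin{equation}\label{eq:loc}
\frac{d\E_y}{dt}+c\mathcal D_y\le C\mathcal I_y+C\int\chi_y^2\big(\ell\|S\|_*^2+\ell^2\|S'\|_*^2\big)d\xi .
\end{equation}

\emph{Step 2. The exterior.} Let $\chi_\infty=1-\chi(\xi/2\xi_0)$ and $\E_\infty=\int\chi_\infty^2\|h\|^2d\xi$. On the support of $\chi_\infty$ we have $\TT=w\cdot\nabla_\xi$ and $\ell=\ell_0$. So \eqref{eq:Gar} gives
\begin{multline*}
\frac{d\E_\infty}{dt}+c\int\frac{\varkappa\chi_\infty^2}{\ell^2}\|h\|_+^2d\xi\le C_1\E_\infty+\frac C{\ell_0}\int_{\xi_0\le|\xi|\le2\xi_0}\|h\|_+^2d\xi\\
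+C\int\frac{\ell^2\chi_\infty^2}{\varkappa}\|S+S'\|_*^2d\xi .
\end{multline*}

\emph{Step 3. Summation.} Put
\[
\E=\int_{|y|\le5\xi_0/2}\ell_y^p\,\E_y\,dy+\ell_0^p\,\E_\infty .
\]
If $\ell_0$ is small in terms of $p$, then \eqref{eq:freeze} gives
\[
\int\ell_y^p\chi_y^2\,dy+\ell_0^p\chi_\infty^2\asymp\ell^p,\qquad \int\ell_y^p\tilde\chi_y^2\,dy\le C\ell^p\mathbf 1_{|\xi|\le3\xi_0},
\]
with constants independent of $p$. The same holds with $p-1$ or $p-2$ in place of $p$.

We have $\partial_t\ell^p\le-p\ell^{p-1}+C_1\ell^p$, since $\partial_t\ell=-1$ for $|\xi|\le\xi_0/2$ and $\ell\asymp\ell_0$ elsewhere. This produces the term in $c_0p$; in the region where $\ell\asymp\ell_0$ it is dominated by $C_1\E$. The error terms add up to at most $C\int_{|\xi|\le3\xi_0}\ell^{p-1}\|h\|_+^2$. Finally $\|h\|_+^2\le C\|h^\perp\|_+^2+C\|h\|^2$, and the part in $h^\perp$ is absorbed by the dissipation because $\ell\le2\ell_0$ is small.
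\end{proof}

\section{The nonlinear Boltzmann equation}\label{sec:nl}

\subsection{The a priori estimate}
Let $p_j=\frac j2-\frac74$. Fix $n\ge20$ such that $c_0p_n-C_0\ge1$, where $c_0,C_0$ are the constants of Proposition \ref{pr:lin} for $q=q_0+3$. Put $q^j=q_0+3+2(n-j)$ for $0\le j\le n$. Our norm is
\[
N(t;h)=\sum_{j=0}^n\int\ell^{p_j}\|\nabla_\xi^jh\|_{q^j}^2\,d\xi .
\]
The embedding $H^2\subset L^\infty$, applied on balls of radius $c\ell^{1/4}$, gives
\begin{equation}\label{eq:Sob}
\|\nabla_\xi^jh(t,\xi)\|_{q^{j+2}}\le CN^{1/2}\ell^{1/2-j/4},\qquad j\le n-2 .
\end{equation}

We add to $G_*$ the first Chapman--Enskog correction. For $0<\xi_1\le\xi_0/2$, let
\[
g_1=\chi(\xi/\xi_1)\,a^2L^{-1}\Big[Aw\cdot\nabla G+\tfrac13\tr A\,(6G+w\cdot\nabla G)\Big].
\]
The bracket has zero mass and momentum, so $g_1$ is well defined and $Pg_1=0$. For $T\le\xi_1^4$, it is of order $\ell$ in every $H_{q,+}$, uniformly in $\xi_1$. Hence $N(t;g_1)\le C\xi_1^3$. Writing $g=G_*+g_1+h$, equation \eqref{eq:g} becomes
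\begin{equation}\label{eq:h}
\partial_th+\TT h=\omega L_{G_*}h+\omega\big(Q(g_1,h)+Q(h,g_1)\big)+\omega Q(h,h)+\mathcal R .
\end{equation}
For $|\xi|\le\xi_1/2$ the residual is
\[
\mathcal R=(\mathsf b\cdot w)(6G+w\cdot\nabla G)+\omega Q(g_1,g_1)-\partial_tg_1-\TT g_1 ,
\]
which is of order $\ell^{-1/4}$ in every $L^2_q$. Elsewhere $\mathcal R$ and its $\xi$-derivatives are bounded independently of $T$.

The parameters are chosen in the order $\ell_0,\eta,\xi_1,T$, where $\eta$ will be the size of $h$. Below, $C$ and $c$ may depend on $n,\ell_0,f_0$, but not on $\eta,\xi_1,T$. The constant $C'$ may also depend on $\xi_1$. We write $U=(\rho,u)=(\int h\,dw,\int hw\,dw)$ and
\begin{gather*}
D_j=\int\ell^{p_j-1}\|\nabla^jh\|_{q^j}^2\,d\xi,\qquad D_j^+=\int\ell^{p_j-1}\|\nabla^jh\|_{q^j,+}^2\,d\xi,\\
D_j^\perp=\int\varkappa\,\ell^{p_j-2}\|\nabla^jh^\perp\|_{q^j,+}^2\,d\xi,\qquad D^+=\sum_{j=0}^nD_j^+ .
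\end{gather*}
Then $D_j^+\le C(D_j^\perp+D_j)$.

\begin{prop}\label{pr:apriori}
If $\ell_0$ is small enough, there is a quadratic functional $E\asymp N$ such that solutions of \eqref{eq:h} satisfy
\begin{equation}\label{eq:apriori}
\frac{dE}{dt}+cD^+\le C\int_{|\xi|\le\xi_0/2}\ell^{-11/4}|U|^2\,d\xi+CE+CED^++C'\tau^{-1/2}.
\end{equation}
\end{prop}

\begin{proof}
Apply $\partial_\xi^\alpha$ with $|\alpha|=j$ to \eqref{eq:h}, and use Proposition \ref{pr:lin} with $(p,q)=(p_j,q^j)$. Let $\E_j$ be the sum over $\alpha$ of the resulting functionals. There are five kinds of source terms.

(1) Terms in which derivatives fall on $\omega$ in $\omega L_{G_*}h$. They are supported where $G_*=G$, so they have the form $\partial^{\alpha'}\omega\,L\partial^{\alpha-\alpha'}h^\perp$. We put them in $S'$. They cost $C\sum_{i<j}D_i^\perp$.

(2) The other linear terms which contain only $\nabla^ih$ with $i<j$. Since $q^i\ge q^j+2$, their norm $\|\cdot\|_{q^j,*}$ is at most $C\ell^{-1-(j-i)/4}\|\nabla^ih\|_{q^i,+}$. We put them in $S$. They cost $C\sum_{i<j}D_i^+$.

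(3) The terms with one derivative on $\mathsf M$, which we put in $S$, and $\omega(Q(g_1,\partial^\alpha h)+Q(\partial^\alpha h,g_1))$, which we put in $S'$. They are supported in $|\xi|\le\xi_0$, where $\varkappa=1$. They cost at most
\[
C_n\int_{|\xi|\le\xi_0}\ell^{p_j}\|\nabla^jh\|_{q^j,+}^2\,d\xi\le C_n\ell_0\,(D_j^\perp+D_j),
\]
with $C_n$ independent of $\ell_0$. For small $\ell_0$ they are absorbed.

(4) The quadratic term, which we put in $S'$. By \eqref{eq:bil} it costs
\[
C\sum_{i+i'\le j}\int\ell^{p_j-2-(j-i-i')/2}\,|\nabla^ih|_1^2\,\|\nabla^{i'}h\|_{q^j+1/2}^2\,d\xi .
\]
If $i\le n-2$, apply \eqref{eq:Sob} to the first factor. Otherwise $i'\le1$ and $j\ge n-1$, and we apply it to the second factor. In both cases the result is at most $CND^+$.

(5) The residual, which we put in $S$. It costs $C'\int\ell^{-5/4}d\xi\le C'\tau^{-1/2}$.

Set $E=\sum_j\delta^j\E_j$ with $\delta$ small. The terms $D_i^\perp$ coming from (1) and (2) are absorbed by the dissipation at level $i$. By the choice of $n$,
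\[
\frac{dE}{dt}+c\sum_{j\le n}D_j^\perp+cD_n\le C\sum_{j<n}D_j+CE+CED^++C'\tau^{-1/2}.
\]
Treating separately the regions where $\ell$ is small and where it is not, we have for every $\delta'>0$
\[
D_j\le C\int\ell^{p_j-1}|\nabla^jU|^2d\xi+\delta'D_j^\perp+C_{\delta'}N .
\]
Interpolation on balls of radius $c\ell^{1/4}$ gives
\[
\sum_{j<n}\int\ell^{p_j-1}|\nabla^jU|^2d\xi\le\delta'D_n+C_{\delta'}\int\ell^{-11/4}|U|^2d\xi .
\]
The part of the last integral over $|\xi|\ge\xi_0/2$ is at most $CN$. Taking $\delta'$ small yields \eqref{eq:apriori}.
\end{proof}

\begin{lem}\label{lem:local}
There is $\eta_0\in(0,1)$, independent of $\xi_1$ and $T$, with the following property. If $E\le\eta_0^2$ at a time $t_1<T$, then \eqref{eq:h} has a unique solution on an interval starting at $t_1$, whose length is bounded below as long as $T-t_1$ is. The solution is continuous in time for the norm $N^{1/2}$, has $D^+\in L^1_t$, and depends continuously on the datum. Moreover $CE\le c$ in \eqref{eq:apriori} whenever $E\le\eta_0^2$.
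\end{lem}

\begin{proof}
First replace $\omega Q(h,h)$ by a given source. Add $\delta\Delta_\xi h$ to the right side, and multiply $\TT$ by $\chi(\delta w)$. The resulting linear problem is parabolic and is solved by Lions' variational theorem. On a compact subinterval of $[0,T)$, \eqref{eq:Gar} and integrations by parts bound $\sup N+\int D^+$ uniformly in $\delta$. Indeed, the only terms of top weight and top order produced by $\TT$ and $g_1$ are supported in $|\xi|\le\xi_0$, and have size at most $C_n\ell^{-1}\|\nabla^jh\|_+^2$. They are absorbed by the dissipation, which is of order $\ell^{-2}$. We then let $\delta\to0$.

The proof of Proposition \ref{pr:apriori} applies to this linear problem, and the first term on the right of \eqref{eq:apriori} is at most $CE/\tau$. The estimate in (4) is bilinear. Hence the Picard map is a contraction for $(\sup E+\int D^+)^{1/2}$ on a ball of radius $C\eta_0$, if $\eta_0$ is small and the time interval is short.
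\end{proof}

\subsection{The main result}
Only the density and the momentum remain to be controlled. We use the quantities
\[
\mathsf v=\rho,\ \text{ with exponent }\gamma=\tfrac12,\qquad \mathsf v=(aJu)_i,\ \text{ with exponent }\gamma=\tfrac52\quad(i=1,2,3).
\]
Let $Z(t)$ be the vector with components
\[
(T/\tau)^{1/8}\,\tau^{|\alpha|/4-\gamma}\,\partial_\xi^\alpha\mathsf v(t,0),\qquad |\alpha|\le4\gamma .
\]
It has $10+3\cdot286=868$ components.

Choose $\psi_0,\dots,\psi_3\in C_c^\infty(\{|w|<1\})$ dual to $1,w_1,w_2,w_3$. Let $\mathcal V$ be the span of the functions
\[
T^{\gamma-|\alpha|/4}\,\frac{\xi^\alpha}{\alpha!}\,\chi(\xi/T^{1/4})\,\Psi,\qquad |\alpha|\le4\gamma .
\]
Here $\Psi=\psi_0$ for $\gamma=\frac12$, and $\Psi=\sum_l(aJ)^{-1}_{li}\psi_l$, taken at $t=0$, for $\gamma=\frac52$. Under $h\mapsto Z(0)$ these functions are sent to the canonical basis. They satisfy $N(0;\cdot)\le C$, and they are bounded pointwise by $CT^{1/2}$.

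\begin{theo}\label{th:frame}
Let $\ell_0$, $\eta$, $\xi_1$, $T$ be small enough, in this order. For every $h_{in}$ with $N(0;h_{in})\le\eta^2$ there is $\phi\in\mathcal V$, with $N(0;\phi)\le C\eta^2$, such that the solution of \eqref{eq:g} with datum $G_*+h_{in}+\phi$ exists on $[0,T)$ and satisfies
\[
\sup_{t<T}N(t;g-G_*-g_1)\le C\eta^2 .
\]
\end{theo}

\subsection{Proof of the main results}

\subsubsection{Proof of Theorem \ref{th:frame}}
Take $\xi_1^3\le\eta^2$. For $\beta\in\R^{868}$ with $|\beta|\le\eta$, let $\phi_\beta\in\mathcal V$ be such that $h(0)=h_{in}-g_1(0)+\phi_\beta$ has $Z(0)=\beta$. By \eqref{eq:Sob}, $N(0;\phi_\beta)+E(0)\le C\eta^2$. Let $t_*(\beta)\le T$ be the supremum of the times up to which the solution exists and satisfies
\begin{equation}\label{eq:boot}
E\le\eta_0^2,\qquad |Z|\le\eta .
\end{equation}

\emph{Step 1. The moment equations.} Let $|\xi|\le\xi_0/2$. There $\int g\,dw=1+\rho$, $\int gw\,dw=u$ and $A=J^{-1}$. The first two moments of \eqref{eq:g} give
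\[
\partial_t\rho=2\,\mathsf b\cdot u-\mathsf M:\nabla u,\qquad
\partial_t(aJu)=aJ\int w\,\big((\mathsf b\cdot w)g-\mathsf Mw\cdot\nabla_\xi g\big)\,dw .
\]
By \eqref{eq:Sob}, for $t<t_*$ and $j\le11$,
\begin{equation}\label{eq:v}
|\nabla^j\partial_t\mathsf v|\le C\ell^{\gamma-3/4-j/4},\qquad |\nabla^j\mathsf v(0,\xi)|\le C\eta\,\ell(0,\xi)^{\gamma-j/4}.
\end{equation}

\emph{Step 2. Decay of the moments.} Assume $T^{1/4}\le\eta$. We claim that
\begin{equation}\label{eq:decay}
|\mathsf v(t,\xi)|\le C\eta\,\ell^\gamma(\ell/T)^{1/8}\qquad\text{for }|\xi|^4\le T,\ t<t_* .
\end{equation}
For the derivatives of order $4\gamma+1$, \eqref{eq:v} gives
\[
|\nabla^{4\gamma+1}\mathsf v(t,\xi)|\le C\eta T^{-1/4}+C\log(T/\tau).
\]
If $|\xi|^4\le\tau$, then \eqref{eq:decay} follows from Taylor's formula at $\xi=0$ and from $|Z|\le\eta$. If $\tau<|\xi|^4\le T$, we integrate \eqref{eq:v} from the time at which $\tau=|\xi|^4$. This adds at most $C\ell^{\gamma+1/4}$, and the claim follows.

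For $|\xi|^4>T$, we have $\ell\asymp|\xi|^4$ at all times, and
\[
|\mathsf v(t,\xi)|\le|\mathsf v(0,\xi)|+CT\ell^{\gamma-3/4}.
\]
Now $\ell^{-11/4}|U|^2\asymp\sum_{\mathsf v}\ell^{-2\gamma-7/4}|\mathsf v|^2$. Therefore
\begin{align*}
\int_0^{t_*}\!\!\int_{|\xi|\le\xi_0/2}\!\ell^{-11/4}|U|^2
&\le\frac{C\eta^2}{T^{1/4}}\int_0^T\!\!\int_{\R^3}\frac{d\xi\,d\tau}{(\tau+|\xi|^4)^{3/2}}+CE(0)+CT^3\!\!\int_{|\xi|^4>T}\frac{d\xi}{|\xi|^{13}}\\
&\le C\eta^2 .
\end{align*}

\emph{Step 3. The energy.} By \eqref{eq:apriori} and Gronwall's lemma,
\[
E(t)\le e^{CT}\big(C\eta^2+C'T^{1/2}\big)\le C\eta^2\qquad\text{for }t<t_*,
\]
if $T$ is small. We choose $\eta$ so that this is at most $\eta_0^2/2$. By Lemma \ref{lem:local}, if $t_*<T$, the solution continues beyond $t_*$ with $E<\eta_0^2$, and $|Z(t_*)|=\eta$.

\emph{Step 4. The topological argument.} By \eqref{eq:v}, each component of $Z$ satisfies
\[
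\tau\dot Z_\alpha=\big(\gamma-\tfrac{|\alpha|}4+\tfrac18\big)Z_\alpha+O(T^{1/4}).
\]
Hence $\tau\frac d{dt}|Z|^2\ge\frac14|Z|^2-CT^{1/4}|Z|$, which is positive when $|Z|=\eta$ and $T$ is small. So $Z$ leaves the ball transversally as soon as it reaches the boundary.

Suppose that $t_*(\beta)<T$ for every $\beta$. Then $t_*$ is continuous, and it vanishes when $|\beta|=\eta$. The map $\beta\mapsto Z(t_*(\beta))$ is then a retraction of the ball onto its boundary, which contradicts Brouwer's theorem. So $t_*(\beta)=T$ for some $\beta$, and Step 3 gives the bound. \qed

\subsubsection{Proof of Theorem \ref{th:main}}
\emph{Step 1. The data.} Let $f_*$ correspond to $G_*$ under \eqref{eq:change} at $t=0$, and transport $\mathcal V$ in the same way. Let $f_{in}$ correspond to $G_*+\phi$, where $\phi$ is given by Theorem \ref{th:frame} with $h_{in}=0$. The function $\phi$ is supported in $\{|\xi|\le T^{1/4},\ |w|\le1\}$ and is bounded by $C\eta T^{1/2}$. Since $G>0$, we have $f_{in}\ge0$.

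We have $f_{in}=f_0$ for $|x|\ge6\ell_0^{5/4}$. Moreover $f\,dx\,dv=g\,d\xi\,dw$ and $|v|\le1+|w|$. So the integral in \eqref{eq:close} is at most an absolute multiple of $\xi_0^3\int G\la w\ra^2$, plus the contribution of $f_0$ in that ball, plus $C\eta T^{5/4}$. It is smaller than $\varepsilon$ if $\ell_0$ and then $T$ are small. The assertions for $f_0=G$ follow in the same way from the bounds on $G$ in $W^{j,1}(\la w\ra^qm)$.

At $t=0$, each derivative $\partial_\xi$ is a combination of $\partial_x$ and $\partial_v$ with smooth coefficients of at most linear growth in $v$. Hence a small perturbation of $f_*$ in $H^n_{x,v}(\la v\ra^{q^0})$ gives an $h_{in}$ which is small both for $N$ and in $L^\infty$. Theorem \ref{th:frame} applies to it, and the corrected datum is nonnegative. It remains to prove (i) and (ii) for all these data.

\emph{Step 2. Regularity and asymptotics.} View \eqref{eq:g} as a heat equation in $w$ with source $\omega Q(g,g)-\TT g$. Recall that $\nabla_wQ(g,g)=Q(\nabla_wg,g)+Q(g,\nabla_wg)$. On compact subintervals of $[0,T)$, each application of the energy estimate for the heat equation gains one derivative in $w$. It costs one derivative in $\xi$ and two powers of $\la w\ra$. Since the datum is smooth, $n\ge20$ and $q^n\ge24$, six applications show that the solution is classical.

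By \eqref{eq:Sob} and the bound on $g_1$,
\[
\|g(t,\xi,\cdot)-G_*(\xi,\cdot)\|_{20}\le C\ell^{1/2}.
\]
For $|\xi|\le\xi_0/2$ we have $G_*=G$, $\partial_tX=-\xi$ and $a^{-3}=\bar\rho$. This is \eqref{eq:profile}. The same inequality gives the bound away from the origin.

\emph{Step 3. Positivity and uniqueness.} We argue as in \cite{MW}. Let $f$ be any solution for which $\sup_x|f|_3$ is locally bounded. We use Kato's inequality and
\[
\la v'\ra^2+\la v_*'\ra^2\le\la v\ra^2+\la v_*\ra^2 .
\]
On the set $\{f<0\}$,
\[
-Q(f,f)\le Q^+(f_+,f_-)+Q^+(f_-,f_+)-f_-\nu[f_+]+f_-\nu[f_-].
\]
Integrating against $\la v\ra^2$, we obtain
\[
\frac d{dt}\int|f_-|_2\,dx\le C\big(1+\sup_x|f|_3\big)\int|f_-|_2\,dx .
\]
So $f\ge0$.

Let $f_1,f_2$ be two such solutions. Put $F=\frac12(f_1+f_2)\ge0$ and $h=f_1-f_2$, so that $\partial_th+v\cdot\nabla_xh=L_Fh$. The same collision inequality gives
\[
\int\big(Q(F,h)+Q(h,F)\big)\operatorname{sign}(h)\la v\ra^2dv\le8\pi\iint F(v_*)|h(v)||V|\la v_*\ra^2\,dv_*dv\le C|F|_3|h|_2 .
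\]
By Gronwall's lemma $h=0$. This completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{A} R. Alonso, Existence of global solutions to the Cauchy problem for the inelastic Boltzmann equation with near-vacuum data, Indiana Univ. Math. J. 58 (2009).
\bibitem{ACG} R. Alonso, E. Carneiro, I. M. Gamba, Convolution inequalities for the Boltzmann collision operator, Comm. Math. Phys. 298 (2010).
\bibitem{ALT} R. Alonso, B. Lods, I. Tristani, Fluid dynamic limit of Boltzmann equation for granular hard-spheres in a nearly elastic regime, arXiv:2008.05173.
\bibitem{BCG} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang, Finite time singularities in the Landau equation with very hard potentials, arXiv:2602.05981.
\bibitem{BGP} A. V. Bobylev, I. M. Gamba, V. Panferov, Moment inequalities and high-energy tails for Boltzmann equations with inelastic interactions, J. Stat. Phys. 116 (2004).
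\bibitem{CHMR} J. A. Carrillo, J. Hu, Z. Ma, T. Rey, Recent development in kinetic theory of granular materials: analysis and numerical methods, arXiv:2001.11206.
\bibitem{CSWX} J. A. Carrillo, R. Shu, L. Wang, W. Xu, To blow-up or not to blow-up for a granular kinetic equation, arXiv:2403.12735.
\bibitem{CIP} C. Cercignani, R. Illner, M. Pulvirenti, The Mathematical Theory of Dilute Gases, Springer, 1994.
\bibitem{CGM} C. Collot, T.-E. Ghoul, N. Masmoudi, Singularity formation for Burgers' equation with transverse viscosity, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{ELM} E. Efrati, E. Livne, B. Meerson, Hydrodynamic singularities and clustering in a freely cooling inelastic gas, arXiv:cond-mat/0412081.
\bibitem{EP} R. S. Ellis, M. A. Pinsky, The first and second fluid approximations to the linearized Boltzmann equation, J. Math. Pures Appl. 54 (1975).
\bibitem{FMAL} I. Fouxon, B. Meerson, M. Assaf, E. Livne, Formation of density singularities in ideal hydrodynamics of freely cooling inelastic gases: a family of exact solutions, arXiv:0704.0084.
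\bibitem{GPV} I. M. Gamba, V. Panferov, C. Villani, On the Boltzmann equation for diffusively excited granular media, Comm. Math. Phys. 246 (2004).
\bibitem{GMM} M. P. Gualdani, S. Mischler, C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, M\'em. Soc. Math. Fr. 153 (2017).
\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang, K. Zhou, On blow-up for the cut-off Boltzmann equation with very hard potentials, arXiv:2611.02970.
\bibitem{KLM} I. Kolvin, E. Livne, B. Meerson, Navier--Stokes hydrodynamics of thermal collapse in a freely cooling granular gas, arXiv:0912.0661.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid II: singularity formation, Ann. of Math. 196 (2022).
\bibitem{MM} S. Mischler, C. Mouhot, Stability, convergence to the steady state and elastic limit for the Boltzmann equation for diffusively excited granular media, Discrete Contin. Dyn. Syst. 24 (2009).
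\bibitem{MW} S. Mischler, B. Wennberg, On the spatially homogeneous Boltzmann equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999).
\bibitem{Rey} T. Rey, A spectral study of the linearized Boltzmann equation for diffusively excited granular media, arXiv:1310.7234.
\bibitem{Roz} O. Rozanova, Formation of singularities in solutions to ideal hydrodynamics of freely cooling inelastic gases, arXiv:1107.0365.
\bibitem{SK} Y. Shizuta, S. Kawashima, Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation, Hokkaido Math. J. 14 (1985).
\bibitem{T} I. Tristani, Boltzmann equation for granular media with thermal force in a weakly inhomogeneous setting, J. Funct. Anal. 270 (2016); arXiv:1311.5168.
\bibitem{V} C. Villani, Mathematics of granular materials, J. Stat. Phys. 124 (2006).
\end{thebibliography}

\end{document}
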